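# Breaking the 4/3 barrier for 3-dimensional matching and 3-set cover

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time $(4/3-\delta)$-approximation for maximum 3-dimensional matching and 3-set packing, where $\delta>0$ is an absolute constant. This improves the ratio $4/3+\varepsilon$ obtained by Cygan in 2013, which is known to be the limit of standard local search. More generally, we beat $(k+1)/3$ for $k$-set packing for every $k\ge3$. The same method beats the ratio $4/3$ of Duh and Fürer (1997) for 3-set cover, and the recent ratio $3/2+\varepsilon$ for weighted 3-set packing. The main idea is that repeated failures of local search produce a fractional packing with small codegrees. The Rödl nibble can then combine this packing profitably with an optimal LP solution.

## 1. Introduction

In *$k$-set packing* we are given a family of sets of size at most $k$. We seek a largest *packing*, that is, a subfamily of pairwise disjoint sets. In the weighted version we maximize total weight. *3-dimensional matching* is the tripartite case of 3-set packing. In *3-set cover* we are given sets of size at most 3 and seek the fewest that cover the ground set.

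### Previous results

**Packing.** Hurkens and Schrijver [HS] obtained the ratio $k/2+\varepsilon$, and Sviridenko and Ward [SW] obtained $(k+2)/3$. Cygan [C] obtained $(k+1)/3+\varepsilon$; see also Fürer and Yu [FY]. All these algorithms use local search. Fürer and Yu showed that local search cannot beat $(k+1)/3$ even with exchanges of size $O(n^{1/5})$. For $k=3$, the ratio $4/3+\varepsilon$ has remained the best known, while ratios below $95/94$ are NP-hard [CC].

Cygan and Kociumaka [CK] obtained $5/4+\varepsilon$ for a special case of 3-dimensional matching, degree-constrained partial orientation. They observed that the $4/3$ analysis is tight only if almost every chosen triple meets three different optimal triples. That observation is our starting point.

**Covering.** To my knowledge, the best ratio for 3-set cover is the $4/3$ of Duh and Fürer [DF].

**Weighted packing.** For weighted 3-set packing, the ratios $1.786$ of Thiery and Ward [TW] and $1.6908$ of Tong and Xu [TX] were recently improved to $3/2+\varepsilon$ by Wang, Yu and Yu [WYY].

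Two preprints of December 2026 [P1, P2] study the best possible ratio as $k\to\infty$. I have seen only excerpts of them, which concern large $k$. I make no claim that Theorem 1 below is the best bound for large $k$.

### New results

**Theorem 1.** *For every $k\ge3$ there is $\delta_k>0$ such that $k$-set packing has a deterministic polynomial-time $\big(\frac{k+1}{3}-\delta_k\big)$-approximation. In particular, 3-dimensional matching has a $(4/3-\delta_3)$-approximation.*

**Theorem 2.** *For some $\delta>0$, 3-set cover has a deterministic polynomial-time $(4/3-\delta)$-approximation.*

**Theorem 3.** *For some $\delta>0$, weighted 3-set packing has a deterministic polynomial-time $(3/2-\delta)$-approximation.*

The constants are effective but extremely small, even for $k=3$. The proof gives $\delta_k=\exp(-k^{O(k)})$. The point of the theorems is that none of these ratios is the approximation threshold.

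The proofs of Theorems 1 and 2 are self-contained, apart from linear programming and perfect hash families. Theorem 3 also uses one inequality from the preprint [WYY], stated in Section 6.

### The idea

Take $k=3$ with unit weights, and let $O$ be an optimal packing, of size $m$.

1. Suppose local search returns a packing $A$ of size only about $\frac34m$. Then almost every triple of $A$ meets three triples of $O$, so almost no pair of elements lies in both a triple of $A$ and a triple of $O$. We can therefore delete *every input triple that shares a pair with $A$* and barely damage the unknown optimum.

2. Repeat this $t$ times. Either some run beats $\frac34m$, or we obtain $t$ packings of size about $\frac34m$ in which no pair is used twice. Their average $x$ is a fractional packing that puts weight at most $1/t$ on each pair.

3. The nibble rounds such an $x$ almost without loss. Moreover, if a random $p$-fraction of the elements is removed, $x$ can be rescaled to keep about a $1-p$ fraction of its value. A single packing would keep only about $1-3p$.

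4. We spend that $p$-fraction of the elements on randomized rounding of an optimal LP solution. This gains at least $(p-3p^2)m$ and costs about $\frac34pm$, which is a net gain for small $p$.

The nibble is due to Rödl [R]. Its fractional form is due to Kahn [K], following Frankl, Rödl and Pippenger, and a derandomized nibble was given by Grable [G]. Section 4 follows the arguments of [C, CK]. Collecting edge-disjoint matchings, and completing a matching by a thinly spread fractional one, both have analogues in stochastic graph matching [B+, BDH]. The new ingredient is the boosting theorem of Section 3, which combines steps 1–4.

### Notation

Two sets *share a pair* if they have at least two common elements. For packings $A$ and $O$, let
$$A[O]=\{S\in A: S\text{ shares a pair with some member of }O\}.$$
Write $a_+=\max(a,0)$.

In Sections 2 and 3, $\mathcal F$ is a family of sets of size exactly $k$ with positive rational weights $w$. Smaller sets are padded with private dummy elements. For a vector $x\in\mathbb Q_{\ge0}^{\mathcal F}$ and distinct elements $u,v$, put
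$$x(v)=\sum_{S\ni v}x_S,\qquad x(uv)=\sum_{S\supseteq\{u,v\}}x_S,\qquad w(x)=\sum_S w(S)x_S .$$
The vector $x$ is a *fractional packing* if $x(v)\le1$ for all $v$. In that case $\sum_{u\ne v}x(uv)\le k-1$. It is *$\gamma$-spread* if $x(uv)\le\gamma$ for all $u\neq v$.

## 2. Mixing a spread fractional packing with an arbitrary one

**Lemma 4.** *Fix rationals $0<p\le\frac1{2k}$, $\sigma>0$, $\lambda\ge0$ and $0<\gamma\le\sigma^2/(2k^3)$, and let $q=1-p$. Let $z$ be any fractional packing and $x$ a $\gamma$-spread fractional packing. In deterministic polynomial time one can find a packing $Q$ and a $(q^{1-k}\gamma)$-spread fractional packing $x'$, supported on sets disjoint from all members of $Q$, such that*
$$w(Q)+\lambda w(x')\ \ge\ p(1-kp)\,w(z)+\lambda(q-\sigma)\,w(x).\tag{1}$$

*Proof.* We describe a random construction and then derandomize it.

**The experiment.** Toss the following independent coins.

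- Each set $S$ has a coin with heads probability $pz_S$. This coin *touches* the elements of $S$.
- Each element $v$ has a coin that touches only $v$. Its heads probability $r_v$ is defined by $(1-r_v)\prod_{S\ni v}(1-pz_S)=q$. This is possible because the product is at least $1-p$.

Let $Q$ consist of the sets that show heads and meet no other set showing heads. Then $Q$ is a packing. A union bound gives $\Pr[S\in Q]\ge pz_S(1-kp)$.

Let $I_v$ indicate that all coins touching $v$ show tails, so $\mathbb E I_v=q$. Let $I_S=\prod_{v\in S}I_v$. Then $\mathbb E I_S$ is the product of the tails probabilities of the coins touching $S$, each counted once. Hence $\mathbb E I_S\ge q^k$. Define
$$J_S=\frac{q\,I_S}{\mathbb E I_S},\qquad y_S=x_SJ_S .$$
We have $\mathbb E y_S=qx_S$ and $y_S\le q^{1-k}x_S\le2x_S$. Every set with $y_S>0$ is disjoint from the members of $Q$.

**Concentration of $y(v)$.** Fix $v$ and condition on $I_v=1$. This fixes the coins touching $v$ and leaves the others independent. For $S\ni v$, the variable $J_S$ has conditional mean 1. So $y(v)$ has conditional mean $x(v)$.

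For $S,T\ni v$, possibly equal, let $\pi$ be the probability that all coins touching both $S$ and $T$, but not $v$, show tails. Then
$$\mathbb E[J_SJ_T\mid I_v=1]=1/\pi,\qquad \pi\ge\mathbb E[I_S\mid I_v=1]\ge q^{k-1}\ge\tfrac12 .$$
Thus the conditional covariance of $J_S$ and $J_T$ is at most $2(1-\pi)$.

Put $\kappa(u,u)=1$, and $\kappa(u,u')=z(uu')$ for $u\ne u'$. Then $\sum_{u'}\kappa(u,u')\le k$. The probability that some coin touching both $u$ and $u'$ shows heads is at most $p\kappa(u,u')$. Therefore
$$1-\pi\le p\sum_{u\in S\setminus\{v\}}\ \sum_{u'\in T\setminus\{v\}}\kappa(u,u').$$
Multiply by $2x_Sx_T$, sum over $S,T\ni v$, and use $x(vu')\le\gamma$. This gives
$$\operatorname{Var}\big(y(v)\mid I_v=1\big)\le2p\sum_{u,u'\ne v}x(vu)\,x(vu')\,\kappa(u,u')\le2p\gamma k(k-1)\le k\gamma.\tag{2}$$
Note that (2) does not require $z$ to be spread.

**Restoring feasibility.** Put
$$x'_S=y_S\Big(1-\sum_{v\in S}(y(v)-1)_+\Big)_+ .$$
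If $y(v)\le1$, then $x'(v)\le1$. Otherwise $x'(v)\le y(v)(2-y(v))_+\le1$. So $x'$ is a fractional packing. Since $x'\le y$, it has the required spread and support.

Let $\theta=\sigma/(2k)$. We have $(y(v)-1)_+\le|y(v)-x(v)|$, and $|a|\le\theta+a^2/(4\theta)$ for every real $a$. Hence
$$x'_S\ \ge\ \varphi_S:=y_S\Big(1-k\theta-\frac1{4\theta}\sum_{v\in S}(y(v)-x(v))^2\Big).$$
For $v\in S$ we have $y_S\le2x_SI_v$. So (2) gives
$$\mathbb E\varphi_S\ge x_S\Big(q-k\theta-\frac{k^2\gamma}{2\theta}\Big)\ge(q-\sigma)x_S .$$
Thus $\Phi=w(Q)+\lambda\sum_Sw(S)\varphi_S$ never exceeds the left side of (1), and $\mathbb E\Phi$ is at least the right side.

**Derandomization.** Expand $\Phi$ into polynomially many terms. Each is a rational number times the indicator that certain coins have prescribed outcomes. We can therefore compute its expectation exactly after any subset of the coins has been fixed. Fix the coins one at a time without decreasing this conditional expectation. ∎

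**Theorem 5.** *For every $k$ and rational $\eta\in(0,1)$ there is $\gamma=\gamma(k,\eta)\ge(\eta/k)^{O(k)}$ with the following property. Fix a rational $0<p\le\frac1{2k}$. Given any fractional packing $z$ and a $\gamma$-spread fractional packing $x$, one can find in deterministic polynomial time a packing of weight at least*
$$p(1-kp)\,w(z)+(1-p-\eta)\,w(x).$$

*Proof.* Let $p_0=\eta/(2k+4)$ and $\sigma=p_0^2$. Define
$$\gamma_j=\frac{\sigma^2}{2k^3}(1-p_0)^{(k-1)j},\qquad\lambda_0=0,\qquad\lambda_{j+1}=p_0(1-kp_0)+(1-p_0-\sigma)\lambda_j .$$
We claim that any $\gamma_j$-spread fractional packing $x$ can be rounded to a packing within its support of weight at least $\lambda_jw(x)$.

This is trivial for $j=0$. To pass from $j$ to $j+1$, apply Lemma 4 on the support of $x$, with $z=x$, probability $p_0$ and $\lambda=\lambda_j$. The resulting $x'$ is $\gamma_j$-spread. Round it by induction and add $Q$.

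Let $j$ be the least integer with $(1-p_0)^j\le p_0$. Then
$$\lambda_j=\frac{1-kp_0}{1+p_0}\big(1-(1-p_0-p_0^2)^j\big)\ge1-(k+2)p_0=1-\eta/2 .$$
Set $\gamma=\gamma_j/2$. Given $z$ and $x$, apply Lemma 4 with probability $p$ and $\lambda=\lambda_j$. The resulting $x'$ is $\gamma_j$-spread, so we can round it by the claim and add $Q$. The bound follows because $\lambda_j(1-p-\sigma)\ge1-p-\eta$. Lemma 4 is used a constant number of times, so the running time is polynomial. ∎

## 3. The boosting theorem

Fix $k$, and put
$$\tau=\frac1{1000k},\qquad K=\frac{k^2}{\tau}.$$
For a packing $C\subseteq\mathcal F'\subseteq\mathcal F$, obtain $\mathcal F'\ominus C$ from $\mathcal F'$ by deleting every set $S$ that shares a pair with some $T\in C$ satisfying $w(S)\le Kw(T)$. The weight condition matters only for Theorem 3. Call a subfamily *reachable* if it arises from $\mathcal F$ by zero or more such operations.

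The next theorem says that an algorithm can be improved whenever its guarantee grows with the weight of the sets that share a pair with the optimum.

**Theorem 6.** *For every $k$ and $L\ge1$ there is $\delta=\delta(k,L)\in(0,\tau]$ with the following property. Let $O$ be a maximum-weight packing of $\mathcal F$, let $W=w(O)$, and let $\beta\le5/6$. Suppose a subroutine, given any reachable $\mathcal F'$, returns packings $B,C\subseteq\mathcal F'$ such that*
$$w(B)\ge(\beta-\delta)W-LD+\tfrac1L\,w(C[O']),\tag{a}$$
$$w(C)\ge(\beta-\tau)W-LD,\tag{b}$$
*where $O'=O\cap\mathcal F'$ and $D=W-w(O')$. Then a packing of weight at least $(\beta+\delta)W$ can be found with a constant number of subroutine calls and deterministic polynomial time.*

The algorithm need not know $O$, $W$ or $\beta$. If $B=C$, as in Theorems 1 and 2, then (b) follows from (a).

*Proof.* Set
$$t=\lceil1/\gamma(k,\tau)\rceil,\qquad M=1+kKL^2,\qquad\delta=\frac{\tau}{2LM^t},\qquad p=\frac1{12k}.$$

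**Algorithm.**

1. Let $\mathcal F_1=\mathcal F$. For $i=1,\dots,t$, run the subroutine on $\mathcal F_i$ to get $B_i$ and $C_i$, and put $\mathcal F_{i+1}=\mathcal F_i\ominus C_i$.
2. From $C_1\cup\dots\cup C_t$, discard every set that shares a pair with a member of a later $C_j$. Let $x$ equal $1/t$ on the remaining sets and $0$ elsewhere.
3. Compute a maximum-weight fractional packing $z$ of $\mathcal F$ by linear programming. Apply Theorem 5 to $z$ and $x$, with $\eta=\tau$.
4. Return the heaviest among this packing and $B_1,\dots,B_t$.

We may assume that $w(B_i)<(\beta+\delta)W$ for all $i$, since otherwise we are done.

**The optimum survives the deletions.** Let $O_i=O\cap\mathcal F_i$ and $D_i=W-w(O_i)$. By (a) and our assumption,
$$w(C_i[O_i])\le L(2\delta W+LD_i).$$
Each member of $O_i\setminus O_{i+1}$ meets some $T\in C_i[O_i]$ and has weight at most $Kw(T)$. Each $T$ meets at most $k$ members of $O_i$. Thus $D_{i+1}-D_i\le kK\,w(C_i[O_i])$, and so
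$$D_{i+1}+2\delta W\le M(D_i+2\delta W).$$
Since $D_1=0$, we get $LD_i\le2L\delta M^tW=\tau W$ for all $i\le t$. Now (b) gives $w(C_i)\ge(\beta-2\tau)W$.

**The vector $x$ is spread and heavy.** Suppose $T\in C_i$ and $T'\in C_j$ share a pair, with $i<j$. Then $w(T')>Kw(T)$, because $T'$ survived round $i$. In particular, no set occurs in two rounds.

For each discarded set, choose a pair that it shares with a later set. Charge its weight to the next set containing that pair. A set $T'$ receives at most $\binom k2$ charges, each less than $w(T')/K$. So the discarded weight is at most $\tau\sum_iw(C_i)\le\tau tW$. Hence
$$(\beta-3\tau)W\le w(x)\le W.$$
Every element lies in at most $t$ remaining sets, and every pair in at most one. So $x$ is a $(1/t)$-spread fractional packing, and Theorem 5 applies.

**The gain.** Since $w(z)\ge W$, step 3 finds a packing of weight at least
$$\big(p(1-kp)+(1-p)\beta-4\tau\big)W=\big(\beta+p(1-\beta-kp)-4\tau\big)W .$$
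Finally, $p(1-\beta-kp)\ge\frac1{12k}\big(\frac16-\frac1{12}\big)=\frac1{144k}>5\tau$, and $\tau\ge\delta$. ∎

## 4. Local search gains from shared pairs

The next lemma appears in [CK, Section 5] for $k=3$, and its proof is essentially Cygan's [C]. We give a full proof for all $k$.

Recall that a graph has *pathwidth* at most $c$ if it has a sequence of vertex sets, called bags, of size at most $c+1$ such that every edge lies in a bag and the bags containing any given vertex form a nonempty interval.

**Lemma 7.** *For $k\ge3$ and $\varepsilon>0$ there is $c$ such that the following holds. Let $H$ be a bipartite graph with sides $P,R$ and maximum degree at most $k$. Suppose there is no $X\subseteq R$ with $|N(X)|<|X|\le c\log(|P|+2)$ for which $H[X\cup N(X)]$ has pathwidth at most $c$. Then*
$$3|R|\le(k+1+\varepsilon)|P|-|\{a\in P:\deg a<k\}|.$$

*Proof.* Let $h=\lceil3/\varepsilon\rceil$, and take $c$ sufficiently large in terms of $k$ and $h$.

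**Peeling.** Start with $P_0=P$ and $R_0=R$. In stage $i$, consider each $a\in P_i$ that is the only $P_i$-neighbour of some vertex of $R_i$, and choose one such vertex $\mu(a)$. Remove all these vertices $a$ and $\mu(a)$ to obtain $P_{i+1}$ and $R_{i+1}$. Fix $i<h$ with $|P_i\setminus P_{i+1}|\le|P|/h$.

For $X\subseteq R_i$, let $\widehat X$ be the smallest superset of $X$ that contains $\mu(a)$ for every $a\in N(\widehat X)\setminus P_i$. This operation commutes with unions. All neighbours of $\mu(a)$ other than $a$ were removed in earlier stages than $a$. Hence $\widehat X$ lies within distance $2h$ of $X$, and $|\widehat X|\le k^h|X|$.

The added vertices have no neighbours in $P_i$, and $\mu$ is a bijection from $N(\widehat X)\setminus P_i$ to $\widehat X\setminus X$. Therefore
$$|\widehat X|-|N(\widehat X)|=|X|-|N(X)\cap P_i|.\tag{3}$$

Let $b_j$ count the vertices of $R_i$ with exactly $j$ neighbours in $P_i$. Apply (3) and the hypothesis to sets $X$ of size one and two. This shows that $b_0=0$, and that the vertices counted by $b_1$ have distinct neighbours in $P_i$. Thus $b_1\le|P|/h$.

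We prove below that
$$b_2\le(1+1/h)|P_i|.\tag{4}$$
Counting the edges between $P_i$ and $R_i$ gives $3|R_i|\le\sum_{a\in P_i}\deg a+b_2+2b_1$. Since $|R\setminus R_i|=|P\setminus P_i|$, it follows from (4) that
$$3|R|\le3|P\setminus P_i|+\sum_{a\in P_i}(\deg a+1)+\varepsilon|P|.$$
In the first two terms, each $a\in P$ contributes at most $k+1$, and at most $k$ if $\deg a<k$. This proves the lemma.

**Proof of (4).** Suppose (4) fails. Regard the vertices counted by $b_2$ as the edges of a multigraph on $P_i$. Take a minimal subgraph with more than $1+1/h$ times as many edges as vertices. It is connected, has minimum degree at least 2, and is not a cycle. It has no path of $h$ vertices of degree 2, since deleting them would remove at most $h+1$ edges.

Suppress its vertices of degree 2. The result is a multigraph $\Gamma$ of minimum degree at least 3, where loops count twice. The edges $f$ of $\Gamma$ correspond to pairwise disjoint sets $X_f\subseteq R_i$ of size at most $h$.

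Put $Z_f=\widehat{X_f}\cup N(\widehat{X_f})$. Say that $f$ and $g$ *conflict* if $Z_f\cap Z_g\ne\emptyset$. Since $H$ has bounded degree, some $\Lambda=\Lambda(k,h)\ge1$ bounds both $|Z_f|$ and the number of edges conflicting with $f$. Choose an integer $r$ with $(4/3)^{r-1}\ge18\Lambda$.

Explore $\Gamma$ from a root, starting with $V_0=\{\text{root}\}$. In round $j\ge1$, examine one at a time the edges incident with $V_{j-1}$ that have not yet been accepted.

- *Reject* an edge if it conflicts with an edge accepted in a round numbered at most $j-r$. Otherwise *accept* it.
- If an accepted edge reaches a new vertex, it is a *tree edge*, and that vertex joins $V_j$. Otherwise it is a *closing edge*.

Stop as soon as there are two closing edges.

Consider the rounds completed before stopping. Let $\ell_j=|V_j|$. Let $e_j$ count the ends of the first closing edge that lie in $V_{j-1}$, so $\sum_je_j\le2$. Let $\rho_j$ count the edges rejected in round $j$. Counting edge ends at $V_{j-1}$ gives
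$$\ell_1\ge3-e_1\ge1,\qquad\ell_j\ge2\ell_{j-1}-e_j-2\rho_j\quad(j\ge2).$$

We show by induction that $\ell_j\ge\frac43\ell_{j-1}$ for $j\ge2$. If $j\le r$, then $\rho_j=0$ and $e_j\le2-e_1\le\frac23\ell_1\le\frac23\ell_{j-1}$. If $j>r$, then $\rho_j\le\Lambda(1+\ell_1+\dots+\ell_{j-r})\le5\Lambda\ell_{j-r}$, so
$$e_j+2\rho_j\le12\Lambda\ell_{j-r}\le12\Lambda(3/4)^{r-1}\ell_{j-1}\le\tfrac23\ell_{j-1}.$$
This completes the induction. The exploration therefore stops within $O(\log(|P|+2))$ rounds.

Let $E'$ consist of the two closing edges and the tree paths from their ends to the root. This subgraph has one more edge than it has vertices, and at most six edges from each round. So $X=\bigcup_{f\in E'}X_f$ satisfies $|X|=|N(X)\cap P_i|+1$. By (3), $|N(\widehat X)|<|\widehat X|$, and $\widehat X$ has logarithmic size.

Let bag $j$ be the union of the sets $Z_f$ over those $f\in E'$ accepted in rounds $j-r+1,\dots,j$. Every edge of $H[\widehat X\cup N(\widehat X)]$ lies within some $Z_f$. Conflicting accepted edges are fewer than $r$ rounds apart, so the bags containing any vertex form an interval. Each bag has at most $6r\Lambda$ vertices. For large $c$, the set $\widehat X$ contradicts the hypothesis. ∎

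We now give an algorithmic form that serves both packing and covering. Let $\mathcal X$ and $\mathcal Y$ be families of nonempty sets of size at most $k$. An *exchange* consists of a packing $X\subseteq\mathcal X$ and a family $Y\subseteq\mathcal Y$ such that $|Y|<|X|$ and $Y$ covers $(\bigcup X)\cap(\bigcup\mathcal Y)$.

**Lemma 8.** *Fix $k\ge3$ and $\varepsilon>0$. There is a deterministic polynomial-time algorithm that either finds an exchange or reports failure. If it reports failure, then all packings $R\subseteq\mathcal X$ and $P\subseteq\mathcal Y$ with $\bigcup P=\bigcup\mathcal Y$ satisfy*
$$3|R|\le(k+1+\varepsilon)|P|-|P[R]|.\tag{5}$$

*Proof.* Suppose $P$ and $R$ violate (5). Their bipartite intersection graph has maximum degree at most $k$, and the members of $P[R]$ have degree less than $k$. Lemma 7 therefore gives an exchange $(X,N(X))$ whose intersection graph has pathwidth at most $c$, with $|X|\le s:=\lceil c\log(|\mathcal Y|+2)\rceil$. It suffices to find some exchange whenever one of this kind exists.

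We use colour coding [AYZ], as in [C]. In polynomial time, construct a family of colourings of the elements with $ks$ colours, such that every set of at most $ks$ elements is coloured injectively by one of them [NSS].

For each colouring, search a directed graph of states. A state records:

- a bag of at most $c+1$ sets, each tagged $\mathcal X$ or $\mathcal Y$;
- for each $\mathcal X$-set in the bag, which of its elements are marked as covered;
- the set of colours used so far;
- how many $\mathcal X$-sets and how many $\mathcal Y$-sets have been introduced, each at most $s$.

There are polynomially many states. The transitions are:

- introduce an $\mathcal X$-set none of whose colours is used, and record its colours as used;
- introduce or drop a $\mathcal Y$-set;
- mark an element of an $\mathcal X$-set in the bag, if it lies in a $\mathcal Y$-set in the bag;
- drop an $\mathcal X$-set once all its elements in $\bigcup\mathcal Y$ are marked.

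Look for a path from the empty state to a state with an empty bag in which more $\mathcal X$-sets than $\mathcal Y$-sets have been introduced.

Any such path gives an exchange. The colours force the $\mathcal X$-sets to be disjoint, and introducing a $\mathcal Y$-set repeatedly only overcounts $|Y|$. Conversely, if the colouring is injective on $\bigcup X$, then following the path decomposition of $(X,N(X))$ gives such a path. ∎

## 5. Unweighted packing and covering

### Proof of Theorem 1

Apply Theorem 6 with unit weights, $\beta=3/(k+1)\le3/4$, $L=k+1$ and $\delta=\delta(k,L)$.

Given $\mathcal F'$, the subroutine starts with $A=\emptyset$. It repeatedly calls Lemma 8 with $\mathcal X=\mathcal F'$, $\mathcal Y=A$ and $\varepsilon=\delta$. An exchange $(X,Y)$ yields the larger packing $(A\setminus Y)\cup X$, which replaces $A$. When the search fails, the subroutine returns $B=C=A$.

Use (5) with $P=A$ and $R=O'$. Since $|A|\le W$, we get
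$$3(W-D)\le(k+1)|A|+\delta W-|A[O']|.$$
Dividing by $k+1$ gives (a), and hence (b).

Theorem 6 now finds a packing of size at least $\big(\frac3{k+1}+\delta\big)W$. Here $t=k^{O(k)}$ and $M=k^{O(1)}$, so $\delta=\exp(-k^{O(k)})$. ∎

### Proof of Theorem 2

Let the ground set have $n$ elements, and let a minimum cover have $m$ sets. Close the family under taking nonempty subsets. This does not change $m$, and it allows any cover to be turned into a partition that is no larger.

Let $\mathcal F$ consist of the sets of size 2 or 3, with weight $w(S)=|S|-1$. Padding the sets of size 2 does not affect which sets intersect or share a pair.

Adding singletons turns a packing $A\subseteq\mathcal F$ into a partition with exactly $n-w(A)$ parts. Hence the optimal packing weight is $W=n-m\le2m$.

If $W\le m/4$, then every partition has at most $n\le5m/4$ parts. So assume $W>m/4$. We apply Theorem 6 with
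$$\beta=1-\frac m{3W}\le\frac56,\qquad L=6,\qquad\delta=\delta(3,6).$$
Note that $\beta W=n-4m/3$.

All weights are 1 or 2, so the operation $\ominus C$ deletes all sets that share a pair with a member of $C$. Thus, for reachable $\mathcal F'$, the family $\mathcal Y$ consisting of $\mathcal F'$ and all singletons is closed under taking nonempty subsets.

The subroutine maintains a partition $R\subseteq\mathcal Y$, starting from the singletons. It repeatedly calls Lemma 8 with $\mathcal X=R$, this $\mathcal Y$, and $\varepsilon=\delta/2$. An exchange yields the smaller cover $(R\setminus X)\cup Y$, which we turn into a partition. When the search fails, the subroutine returns $B=C=A$, where $A$ consists of the non-singleton parts of $R$.

Let $P$ be the partition obtained by adding singletons to $O'$. It has $m+D$ parts. A set of size at most 3 shares a pair with at most one member of a packing. Therefore
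$$|P[R]|\ge|A[O']|\ge\tfrac12w(A[O']).$$
By (5) and $m<4W$,
$$\begin{aligned}w(A)=n-|R|&\ge n-\frac{4+\varepsilon}3(m+D)+\frac16w(A[O'])\\&\ge(\beta-\delta)W-2D+\frac16w(A[O']).\end{aligned}$$
This gives (a), and hence (b). Theorem 6 yields a partition with at most
$$n-(\beta+\delta)W=\frac43m-\delta W\le\Big(\frac43-\frac\delta4\Big)m$$
parts. Replace each part by an input set that contains it. ∎

## 6. Weighted 3-set packing

For packings $A$ and $X$, let $N_A(X)$ be the set of members of $A$ that meet a member of $X$. Given weights $\omega$, the *gain* of $X$ is $g(X)=\omega(X)-\omega(N_A(X))$.

**Proposition 9** (Wang, Yu and Yu [WYY, Theorem 3]). *Let $A,O$ be packings of sets of size at most 3 with no common member. Let $\omega\ge0$ be weights that are positive on $O$, and let $h\ge1$ be an integer. Suppose that*
$$\sum_{S\in X}\omega(S)^{12/7}\le\sum_{S\in N_A(X)}\omega(S)^{12/7}\tag{6}$$
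*for every $X\subseteq O$ with $|X|\le4^h-1$. Then*
$$\omega(O)\le\alpha_h\,\omega(A)+\tfrac16G,\qquad\alpha_h=\tfrac32+\tfrac7{8h}.$$
*Here $G$ is the maximum of $\sum_{a\in A}g(X_a)_+$ over all assignments of each member of $O$ to a member of $A$ that it meets, and $X_a$ is the group assigned to $a$.*

The statement depends only on the weighted intersection graph. Every bipartite graph of maximum degree at most 3 arises as such a graph: take its edges as elements and pad with private elements.

### Proof of Theorem 3

We apply Theorem 6 with $k=3$, $\beta=2/3$, $L=24/\tau$ and $\delta=\delta(3,L)$. Fix $h\ge2$ with $1/\alpha_h\ge2/3-\delta/4$, and note that $\alpha_h\le2$. The subroutine is the algorithm of [WYY] with an additional output $C$.

**Rounding the weights.** Let $J=\lceil28|\mathcal F|/\delta\rceil$, and let $w_{\max}\le W$ be the largest weight. Round each $w(S)$ down to the nearest value $\omega(S)=(j_S/J)^7w_{\max}$ with $j_S\in\{0,\dots,J\}$. Each set loses at most $7w_{\max}/J$. So every subfamily loses at most $\delta W/4$.

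**The subroutine.** Given $\mathcal F'$, proceed as follows.

1. By local search, find a packing $A\subseteq\mathcal F'$ such that (6) holds for every packing $X\subseteq\mathcal F'\setminus A$ with $|X|\le4^h-1$. Each improvement increases the integer $\sum_{S\in A}j_S^{12}\le|\mathcal F|J^{12}$, so this takes polynomial time.
2. List the packings $X\subseteq\mathcal F'\setminus A$ with $|X|\le3$ and $g(X)>0$, in order of nonincreasing gain. Accept each one that is element-disjoint from those already accepted. Let $\Delta$ be the total accepted gain.
3. Obtain $B$ from $A$ by inserting all accepted $X$ and removing the sets they meet. Obtain $C$ in the same way, but use only the accepted $X$ with $g(X)\ge\frac\tau2\omega(X)$.

The accepted sets together form a packing, of weight at most $W$. Hence
$$\omega(B)\ge\omega(A)+\Delta,\qquad\omega(C)\ge\omega(A)+\Delta-\tfrac\tau2W.\tag{7}$$

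**Shared pairs in $A$.** Form the intersection graph of $A\setminus O'$ and $O'\setminus A$, omitting the members of $O'$ with $\omega=0$. It satisfies (6). Let $G$ be its maximum assignment gain, as in Proposition 9.

Each member of $A^\circ=A[O']\setminus O'$ has degree at most 2 in this graph. For each $a\in A^\circ$, attach a new leaf of weight $\omega(a)/8$ to $a$, and then multiply the weight of $a$ by $33/32$.

The maximum degree is still at most 3. Condition (6) is preserved, because $8^{-12/7}\le1/32\le(33/32)^{12/7}-1$. The maximum assignment gain grows by at most $\omega(A^\circ)/8$. Applying Proposition 9 to the new graph gives
$$\omega(O'\setminus A)+\tfrac18\omega(A^\circ)\le\alpha_h\Big(\omega(A\setminus O')+\tfrac1{32}\omega(A^\circ)\Big)+\tfrac16\Big(G+\tfrac18\omega(A^\circ)\Big).$$
We have $\frac18-\frac2{32}-\frac1{48}=\frac1{24}$. We can also add back the members of $A\cap O'$, since $1+\frac1{24}\le\alpha_h$. Thus
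$$\omega(O')+\tfrac1{24}\omega(A[O'])\le\alpha_h\,\omega(A)+\tfrac16G.\tag{8}$$

**Shared pairs in the accepted sets.** Let $\Delta^\circ$ be the total gain of the accepted $X$ with $X[O']\ne\emptyset$.

Consider an assignment attaining $G$. Each group of positive gain is listed in step 2. So it meets an accepted $X$, possibly itself, whose gain is at least as large. The groups are element-disjoint, and an accepted $X$ has at most nine elements. Hence $X$ meets at most nine groups, and at most eight if $X[O']\ne\emptyset$. It follows that
$$G\le9\Delta-\Delta^\circ.$$
By the definition of $C$, we also have $\omega(C[O'])\le\omega(A[O'])+\frac2\tau\Delta^\circ$. Substituting both bounds into (8) gives
$$\omega(O')+\tfrac\tau{12}\,\omega(C[O'])\le\alpha_h(\omega(A)+\Delta).$$

Divide by $\alpha_h$, and use $W-D-\delta W/4\le\omega(O')\le W$. We obtain
$$\omega(A)+\Delta\ge\Big(\frac23-\frac\delta2\Big)W-D+\frac\tau{24}\,\omega(C[O']).$$
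Combine this with (7), $w\ge\omega$, $\omega(C[O'])\ge w(C[O'])-\delta W/4$ and $\delta\le\tau$. This gives (a) and (b). Theorem 6 finds a packing of weight at least $(2/3+\delta)W$. ∎

## 7. Concluding remarks

The locality lower bound of [FY] does not apply to our algorithm. When local search fails, its outputs are used to build a fractional solution, and the final packing is rounded from that solution and the LP optimum.

The constants are small because the bound on the damage to the optimum grows geometrically over $t$ rounds, while the nibble needs $t$ to be large. A numerically substantial improvement, such as the ratio $1.3$ for 3-dimensional matching, remains open and appears to need a further idea.
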